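\documentclass[11pt]{article}
\usepackage[margin=1in,letterpaper]{geometry}
\usepackage[T1]{fontenc}
\usepackage[sc]{mathpazo}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{algorithm,algorithmic}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\Adj}{Adj}
\renewcommand{\algorithmicrequire}{\textbf{Input}}

\title{On Descent Methods for $1/4$-Approximate Nash Equilibria\\ in Bimatrix Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article studies the best approximation of Nash equilibria that can be guaranteed in polynomial time in bimatrix games. The bounds $0.3393$ and $1/3$ are known to be tight for the Tsaknakis--Spirakis algorithm and for its refinement by Deligkas, Fasoulakis, and Markakis. The best guarantee so far, due to Li and Li, is about $0.30954+\delta$. All three algorithms descend on the maximum regret and differ in how they adjust the stationary point. We change the function on which the descent is run. In the new function, the best-response payoff of a player is replaced by an average over responses that also penalize the payoff of the opponent. The result is a deterministic polynomial-time algorithm that finds a $1/4$-approximate Nash equilibrium of every bimatrix game. For symmetric games, the same descent finds a symmetric $(12/55+\delta)$-approximate equilibrium, which improves the bound $1-1/\sqrt2+\delta$ of Soleymani, Jaillet, and Farina. The proofs are elementary and need no computer assistance.
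\end{abstract}

\section{Introduction}\label{sec:intro}

In a Nash equilibrium, no player benefits from deviating alone. Every finite game has one \cite{Nash}, but finding one is PPAD-complete, even with two players \cite{DGP,CDT}. It is therefore natural to ask for an $\epsilon$-approximate Nash equilibrium, in which payoffs lie in $[0,1]$ and a deviation gains at most $\epsilon$. For every constant $\epsilon>0$ this takes quasi-polynomial time \cite{LMM}. For small constants, quasi-polynomial time is necessary under the exponential time hypothesis for PPAD \cite{Rub}. The smallest $\epsilon$ attainable in polynomial time is unknown.

The first guarantees were $3/4$, by Kontogiannis et al.\ \cite{KPS}, and $1/2$, by Daskalakis et al.\ \cite{DMP1}. They were lowered to $0.382+\delta$ by Daskalakis et al.\ \cite{DMP2} and to $0.364$ by Bosse et al.\ \cite{BBM}. Here and below, $\delta>0$ is an arbitrarily small constant. Tsaknakis and Spirakis (TS) \cite{TS} reached $0.3393+\delta$. Their algorithm descends to a stationary point of the maximum regret and then adjusts that point with the help of a dual solution. Deligkas, Fasoulakis, and Markakis (DFM) \cite{DFM} obtained $1/3+\delta$ from a finer adjustment. Chen, Deng, Huang, Li, and Li \cite{CDHLL} proved that the bounds $0.3393$ and $1/3$ are tight for these two algorithms, and that a stationary point itself can have regret $1/2$.

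The bound $1/3$ was passed in 2026. Li and Li \cite{LL} kept the TS descent, added further mixing operations, and proved a guarantee of about $0.30954+\delta$ with a computer-aided analysis. (They also report an earlier preprint of Gondauri announcing $1/3-7.5\times10^{-45}$.) For symmetric games, Soleymani, Jaillet, and Farina \cite{SJF} used a sequence of zero-sum games to find a symmetric $(1-1/\sqrt2+\delta)$-approximate equilibrium, where $1-1/\sqrt2\approx0.29289$. This improved the bound $1/3+\delta$ of Kontogiannis and Spirakis \cite{KS}. To our knowledge, these are the best results to date.

In this work, we give a polynomial-time algorithm with approximation ratio $1/4$ for all bimatrix games (Theorem~\ref{thm:main}). For symmetric equilibria of symmetric games we obtain $12/55+\delta$, where $12/55\approx0.21818$ (Theorem~\ref{thm:sym}).

The improvement comes from the descent, and our adjustment is a simple one. Let $R$ and $C$ be the payoff matrices. The regret of the row player involves her best response in $R$. We use her best responses in the zero-sum games $R-sC$ instead, average their values over $s\in[0,1]$, and do the same for the column player. At a stationary point of the resulting function, a weighted average of the two regrets is bounded by payoffs between the dual strategies, as in the TS analysis. However, each such payoff is now multiplied by a factor $1-s$. For a suitable distribution of $s$, the penalties cause almost no loss elsewhere, and the mean of $s$ is about $1/2$. This turns the bound $1/2$ into $1/4$. The remaining work is to control both regrets at once.

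\textbf{Ideas from earlier work.} The scheme of descending, extracting a dual solution, and testing stationarity against that solution is due to \cite{TS}; our notation for it follows \cite{CDHLL}. Our adjustment is the operation called $\mathsf{SimpleMixing}$ in \cite{DLL,LL}, a variant of the regret equalization in \cite{TS}. Analyzing it by mixing with a best response is standard \cite{DMP1,BBM,TS}, and so is the use of profiles with high payoffs for both players \cite{DMP2,TS,KS}. The zero-sum game $R-C$ was used in \cite{BBM}, other auxiliary zero-sum games appear in \cite{SJF}, and descent on the duality gap of a zero-sum game is studied in \cite{FMRS}. What is new here is the objective function, with its weighted family of penalties, and the analysis of its stationary points.

Section~\ref{sec:prelim} fixes the notation, and Section~\ref{sec:algo} presents the objective function and the algorithm. Section~\ref{sec:bound} proves the bound $1/4$. Section~\ref{sec:sym} treats symmetric games, and Section~\ref{sec:disc} lists open problems. The appendices contain the calculations with the weights and the descent procedure.

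\section{Definitions and Notations}\label{sec:prelim}

A bimatrix game is a pair of rational matrices $R,C\in[0,1]^{m\times n}$. The mixed strategies of the row and column players form the simplices $\Delta_m$ and $\Delta_n$. We write $e_i$ for the $i$th pure strategy and $\max(u)$ for the largest entry of a vector $u$. For a real number $t$, let $t^+=\max\{t,0\}$. For a matrix $A$ and arbitrary real vectors $x,y$, we write $A(x,y)=x^TAy$.

The \emph{regrets} at $(x,y)\in\Delta_m\times\Delta_n$ are
\[
f_R(x,y):=\max(Ry)-R(x,y),\qquad f_C(x,y):=\max(C^Tx)-C(x,y),
\]
and $f:=\max\{f_R,f_C\}$. The pair $(x,y)$ is an \emph{$\epsilon$-approximate Nash equilibrium} if $f(x,y)\le\epsilon$. For fixed $y$, the function $f_R(\cdot,y)$ is affine and $f_C(\cdot,y)$ is convex and piecewise linear. The same holds with the players exchanged.

Throughout, $\lambda\in[-1/4,1/4]$ is a parameter that distributes weight between the players. We always write
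\[
\rho:=\tfrac12+\lambda,\qquad \sigma:=\tfrac12-\lambda,\qquad N_\lambda:=\rho R+\sigma C .
\]

\section{Algorithms}\label{sec:algo}

In this section, we define the objective function and its stationary points. We then describe the adjustment and state the algorithm.

For $s\in[0,1]$, the \emph{penalized best-response values} are
\[
h_R(s,y):=\max_{a\in\Delta_m}\{R(a,y)-sC(a,y)\},\qquad
h_C(s,x):=\max_{b\in\Delta_n}\{C(x,b)-sR(x,b)\}.
\]
Fix a positive integer $k$, and let $s_j:=j/k$ for $j=0,\dots,k$. Define
\[
\varphi_\lambda(s):=\frac1{2(1+s)^2}+\frac{\lambda}{(1+s)^4},\qquad
\alpha_j(\lambda):=\begin{cases}\varphi_\lambda(s_j)-\varphi_\lambda(s_{j+1}),&0\le j<k,\\ \varphi_\lambda(1),&j=k.\end{cases}
\]
On $[0,1]$ the function $\varphi_\lambda$ is positive. It is also strictly decreasing, since $\varphi_\lambda'(s)=-(1+s)^{-3}\bigl(1+4\lambda(1+s)^{-2}\bigr)$ and $\lambda\ge-1/4$. Hence the weights $\alpha_j(\lambda)$ are positive. They are affine in $\lambda$ and satisfy
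\begin{equation}\label{eq:tails}
\sum_{j\ge i}\alpha_j(\lambda)=\varphi_\lambda(s_i),\qquad \sum_j\alpha_j(\lambda)=\rho,\qquad \sum_j\alpha_j(-\lambda)=\sigma .
\end{equation}
Now let
\begin{align*}
\Phi_\lambda(x,y)&:=\sum_{j=0}^k\alpha_j(\lambda)\,h_R(s_j,y)+\sum_{j=0}^k\alpha_j(-\lambda)\,h_C(s_j,x)-N_\lambda(x,y),\\
\Phi(x,y)&:=\max\{\Phi_{-1/4}(x,y),\Phi_{1/4}(x,y)\}.
\end{align*}
Since $\Phi_\lambda$ is affine in $\lambda$, we have $\Phi\ge\Phi_\lambda$ for all $\lambda\in[-1/4,1/4]$. The descent minimizes $\Phi$. For comparison, if every penalty $s_j$ were replaced by $0$, then $\Phi_\lambda$ would be $\rho f_R+\sigma f_C$.

We define stationarity through a linearization of $\Phi_\lambda$.

\begin{definition}\label{def:sp}
Let $\delta\ge0$. A pair $(x,y)\in\Delta_m\times\Delta_n$ is a \emph{$\delta$-stationary point} of $\Phi$ with \emph{dual solution} $(\lambda,a_0,\dots,a_k,b_0,\dots,b_k)$ if the following hold.
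\begin{enumerate}
\item We have $\lambda\in[-1/4,1/4]$. Each $a_j\in\Delta_m$ attains the maximum in $h_R(s_j,y)$, and each $b_j\in\Delta_n$ attains the maximum in $h_C(s_j,x)$.
\item For all $(x',y')\in\Delta_m\times\Delta_n$ we have $T(x',y')\ge\Phi(x,y)-\delta$, where
\begin{align*}
T(x',y'):={}&\sum_j\alpha_j(\lambda)\,(R-s_jC)(a_j,y')+\sum_j\alpha_j(-\lambda)\,(C-s_jR)(x',b_j)\\
&-N_\lambda(x',y)-N_\lambda(x,y')+N_\lambda(x,y).
\end{align*}
\end{enumerate}
\end{definition}

Note that $T(x,y)=\Phi_\lambda(x,y)$, and that $a_0$ and $b_0$ are ordinary best responses to $y$ and $x$. The next proposition is proved in Appendix~\ref{app:DP}.

\begin{proposition}\label{prop:descent}
For rational $\delta\in(0,1]$, a $\delta$-stationary point of $\Phi$ and a dual solution can be computed by solving $O(\delta^{-2})$ linear programs. The total time is polynomial in $k$, $1/\delta$, and the size of the input.
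\end{proposition}

The adjustment lets one player re-optimize. Given $(x,y)$, we minimize $f(x',y)$ over $x'\in\Delta_m$ and $f(x,y')$ over $y'\in\Delta_n$. Both problems are linear programs. We denote the better of the two resulting pairs by $\Adj(x,y)$. The whole method is Algorithm~\ref{algo:main}.

\begin{algorithm}[ht]
\caption{Finding a $1/4$-approximate Nash equilibrium}\label{algo:main}
\begin{algorithmic}[1]
\REQUIRE Payoff matrices $R,C\in[0,1]^{m\times n}$.
\IF{$R_{ij}+C_{ij}>5/3$ for some $i,j$}
\RETURN $\Adj(e_i,e_j)$
\ENDIF
\STATE $k\leftarrow20000$, $\delta\leftarrow1/k$.
\STATE Compute a $\delta$-stationary point $(x,y)$ of $\Phi$ by Algorithm~\ref{algo:dp}.
\RETURN $\Adj(x,y)$
\end{algorithmic}
\end{algorithm}

\section{The Approximation Ratio $1/4$}\label{sec:bound}

Our main result is the following.

\begin{theorem}\label{thm:main}
Algorithm~\ref{algo:main} is deterministic, runs in polynomial time, and returns a $1/4$-approximate Nash equilibrium of every bimatrix game.
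\end{theorem}

We prepare the proof in three steps. First, we record what must be true when the adjustment fails (Lemma~\ref{lem:adj}). Second, we bound the weighted regret $\rho f_R+\sigma f_C$ at a stationary point (Propositions~\ref{prop:key} and~\ref{prop:upper}). Third, we bound the difference of the two regrets (Lemma~\ref{lem:diff}). The last two bounds will be incompatible with a failure of the adjustment.

\begin{lemma}\label{lem:adj}
Suppose that $f(\Adj(x,y))>1/4$ and $f_R(x,y)\ge f_C(x,y)$. Let $w$ be a best response to $y$ and $z$ a best response to $x$, and put $H=C(w,y)$ and $H'=R(x,z)$. Then $H,H'<3/4$, and the regrets at $(x,y)$ satisfy
\begin{equation}\label{eq:adj}
f_R>\frac14+\max\Bigl\{\frac14,H\Bigr\}\,(f_R-f_C).
\end{equation}
In particular, $f_R+f_C>1/3$.
\end{lemma}

\begin{proof}
Every pair that differs from $(x,y)$ in at most one strategy has $f>1/4$. Since $f(w,y)\le1-H$ and $f(x,z)\le1-H'$, we get $H,H'<3/4$. Also $f_R=f(x,y)>1/4$, so $t:=1/(4f_R)$ lies in $(0,1)$.

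Let $x'=tx+(1-t)w$. Then $f_R(x',y)=tf_R=1/4$, so $f_C(x',y)>1/4$. By convexity,
\[
tf_R=\tfrac14<f_C(x',y)\le tf_C+(1-t)(1-H).
\]
Dividing by $t$ gives $(4f_R-1)(1-H)>f_R-f_C$, that is,
\[
f_R>\frac14+\frac{f_R-f_C}{4(1-H)}.
\]
The factor $1/(4(1-H))$ is at least $1/4$. It is also at least $H$, because $4H(1-H)\le1$. This proves \eqref{eq:adj}. Finally, \eqref{eq:adj} implies $3f_R+f_C>1$, and hence $f_R+f_C>1/3$.
\end{proof}

We now turn to the second step. The properties of the weights that we need are collected in the next lemma, whose proof is a calculation given in Appendix~\ref{app:calc}. Put
\[
q(\lambda):=\frac{17}{24}\lambda^2+\frac1{24}(-\lambda)^+ .
\]

\begin{lemma}\label{lem:weights}
For every $k\ge1$ and $\lambda\in[-1/4,1/4]$, the following statements hold.
\begin{enumerate}[(a)]
\item For $1\le i\le k$, \ $\displaystyle s_i\varphi_\lambda(s_i)-\sigma\sum_{j<i}\alpha_j(\lambda)(1-s_j)\le q(\lambda)$.
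\item $\displaystyle\sum_j\alpha_j(\lambda)(1-s_j)\le\frac14+\frac{17}{24}\lambda+\frac\rho k$.
\item $\displaystyle\sum_{i,j}\alpha_i(\lambda)\alpha_j(-\lambda)\min\{1-s_i,1-s_j\}\ge\frac7{96}-\frac9{16}\lambda^2$.
\item Write $\alpha_j(\lambda)=\alpha_j(0)+\lambda\gamma_j$. Then $\gamma_j\ge0$, $\sum_j\gamma_j=1$, and $\sum_j\gamma_js_j\le7/24$.
\end{enumerate}
\end{lemma}

From now on, $(x,y)$ is a $\delta$-stationary point of $\Phi$ with dual solution $(\lambda,a_0,\dots,a_k,b_0,\dots,b_k)$. Regrets without arguments are taken at $(x,y)$. We abbreviate
\[
\alpha_j:=\alpha_j(\lambda),\qquad \alpha_j':=\alpha_j(-\lambda),\qquad H:=C(a_0,y),\qquad H':=R(x,b_0).
\]

A penalized response $a_j$ may earn much less than a best response. The following lemma shows that this loss is compensated by the payoffs that the responses with smaller penalties leave to the opponent.

\begin{lemma}\label{lem:frontier}
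We have
\begin{align*}
\sum_j\alpha_j\bigl[R(a_j,y)+\sigma(1-s_j)C(a_j,y)\bigr]&\ge\rho\max(Ry)-q(\lambda)H,\\
\sum_j\alpha_j'\bigl[C(x,b_j)+\rho(1-s_j)R(x,b_j)\bigr]&\ge\sigma\max(C^Tx)-q(-\lambda)H'.
\end{align*}
\end{lemma}

\begin{proof}
The second inequality is the first one with the players exchanged and $\lambda$ replaced by $-\lambda$. To prove the first, let $A_j=R(a_j,y)$ and $H_j=C(a_j,y)$, and let $d_i=H_{i-1}-H_i$ for $1\le i\le k$. The strategy $a_i$ is optimal for the penalty $s_i$, and $a_{i-1}$ is optimal for $s_{i-1}$. Comparing each with the other gives
\[
s_{i-1}d_i\le A_{i-1}-A_i\le s_id_i .
\]
As $s_{i-1}<s_i$, it follows that $d_i\ge0$. Using $A_0=\max(Ry)$ and $H_k\ge0$, we obtain
\[
A_j\ge\max(Ry)-\sum_{i\le j}s_id_i,\qquad H_j\ge\sum_{i>j}d_i,\qquad \sum_id_i\le H_0=H .
\]
We substitute the first two bounds, exchange the order of summation, and use \eqref{eq:tails}:
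\[
\sum_j\alpha_j\bigl[A_j+\sigma(1-s_j)H_j\bigr]\ge\rho\max(Ry)-\sum_{i=1}^kd_i\Bigl[s_i\varphi_\lambda(s_i)-\sigma\sum_{j<i}\alpha_j(1-s_j)\Bigr].
\]
By Lemma~\ref{lem:weights}(a), each bracket on the right is at most $q(\lambda)$. Since $q(\lambda)\ge0$, the claim follows.
\end{proof}

The central inequality comes from moving each player towards the average of her dual strategies.

\begin{proposition}\label{prop:key}
Let
\[
P:=\sum_{i,j}\alpha_i\alpha_j'\bigl[(1-s_j)R(a_i,b_j)+(1-s_i)C(a_i,b_j)\bigr].
\]
Then $\rho f_R+\sigma f_C\le P+q(\lambda)H+q(-\lambda)H'+\delta$.
\end{proposition}

\begin{proof}
Let $W=\sum_i\alpha_ia_i$ and $Z=\sum_j\alpha_j'b_j$. These are nonnegative vectors whose entries sum to $\rho$ and $\sigma$. Hence $x'=\sigma x+W$ and $y'=\rho y+Z$ are mixed strategies, with $x'-x=W-\rho x$ and $y'-y=Z-\sigma y$. Since $T(x,y)=\Phi_\lambda(x,y)\le\Phi(x,y)$, stationarity gives
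\begin{align*}
-\delta\le T(x',y')-T(x,y)={}&\sum_i\alpha_i(R-s_iC)(a_i,Z-\sigma y)+\sum_j\alpha_j'(C-s_jR)(W-\rho x,b_j)\\
&-N_\lambda(W-\rho x,y)-N_\lambda(x,Z-\sigma y).
\end{align*}
We group the terms on the right by their arguments.
\begin{itemize}
\item The terms at $(a_i,b_j)$ add up to $P$.
\item The terms at $(a_i,y)$ involve the matrix $-\alpha_i[\sigma(R-s_iC)+N_\lambda]=-\alpha_i[R+\sigma(1-s_i)C]$.
\item The terms at $(x,b_j)$ involve the matrix $-\alpha_j'[\rho(C-s_jR)+N_\lambda]=-\alpha_j'[C+\rho(1-s_j)R]$.
\item The terms at $(x,y)$ add up to $N_\lambda(x,y)$.
\end{itemize}
The second and third groups are the negatives of the sums in Lemma~\ref{lem:frontier}. Therefore
\[
-\delta\le P-\rho\max(Ry)-\sigma\max(C^Tx)+N_\lambda(x,y)+q(\lambda)H+q(-\lambda)H'.
\]
It remains to note that $\rho\max(Ry)+\sigma\max(C^Tx)-N_\lambda(x,y)=\rho f_R+\sigma f_C$.
\end{proof}

\begin{remark}
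The case $\lambda=0$ explains the weights. As $k\to\infty$, the left side of Lemma~\ref{lem:weights}(a) tends to $\frac12\bigl[(1+s)\varphi_0(s)+\int_0^s\varphi_0-\frac12\bigr]$, and $\varphi_0$ is exactly the function that makes this vanish. Proposition~\ref{prop:key} and Lemma~\ref{lem:weights}(b) then give $(f_R+f_C)/2\le1/4+O(1/k)+\delta$. Without penalties, the same test gives only $1/2$. The term $\lambda(1+s)^{-4}$ keeps the loss $q(\lambda)$ small when the players have different weights.
\end{remark}

The first line of Algorithm~\ref{algo:main} gives us some additional room.

\begin{proposition}\label{prop:upper}
If all entries of $R+C$ are at most $5/3$, then
\[
\rho f_R+\sigma f_C\le\frac14-\frac7{288}-\frac{59}{48}\lambda^2+q(\lambda)H+q(-\lambda)H'+\frac1{2k}+\delta .
\]
\end{proposition}

\begin{proof}
Let $r,c\le1$ with $r+c\le5/3$. If $u\ge v\ge0$, then $ur+vc=(u-v)r+v(r+c)\le u+v-v/3$. By symmetry, $ur+vc\le u+v-\frac13\min\{u,v\}$ for all $u,v\ge0$. We apply this to each term of $P$, and then use Lemma~\ref{lem:weights}(b) for $\pm\lambda$ and Lemma~\ref{lem:weights}(c):
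\begin{align*}
P&\le\rho\sum_j\alpha_j'(1-s_j)+\sigma\sum_i\alpha_i(1-s_i)-\frac13\sum_{i,j}\alpha_i\alpha_j'\min\{1-s_i,1-s_j\}\\
&\le\Bigl(\frac14-\frac{17}{12}\lambda^2+\frac{2\rho\sigma}k\Bigr)-\Bigl(\frac7{288}-\frac3{16}\lambda^2\Bigr)
\le\frac14-\frac7{288}-\frac{59}{48}\lambda^2+\frac1{2k}.
\end{align*}
Now apply Proposition~\ref{prop:key}.
\end{proof}

For the third step, recall that the TS descent makes the two regrets equal. Ours does not. However, unless the row player already has the largest allowed weight, her regret can exceed that of the column player by little more than $7H/24$. A large $H$, in turn, makes the adjustment more effective by \eqref{eq:adj}.

\begin{lemma}\label{lem:diff}
We have $\bigl(\sigma-\frac14\bigr)\bigl(f_R-f_C-\frac7{24}H\bigr)\le\delta$.
\end{lemma}

\begin{proof}
The slope of the affine function $\lambda\mapsto\Phi_\lambda(x,y)$ is
\[
M=\sum_j\gamma_j\bigl[h_R(s_j,y)-h_C(s_j,x)\bigr]-R(x,y)+C(x,y).
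\]
Choosing $a=a_0$ in the definition of $h_R$ gives $h_R(s,y)\ge\max(Ry)-sH$. Since $R$ is nonnegative, $h_C(s,x)\le\max(C^Tx)$. By Lemma~\ref{lem:weights}(d), $M\ge f_R-f_C-\frac7{24}H$.

Stationarity at $(x',y')=(x,y)$ gives $\Phi_\lambda(x,y)\ge\Phi_{1/4}(x,y)-\delta$, that is, $(\frac14-\lambda)M\le\delta$. The lemma follows because $\frac14-\lambda=\sigma-\frac14\ge0$.
\end{proof}

We can now combine the three steps.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The running time follows from Proposition~\ref{prop:descent}. If $R_{ij}+C_{ij}>5/3$, then the regrets at $(e_i,e_j)$ sum to at most $2-R_{ij}-C_{ij}<1/3$. By Lemma~\ref{lem:adj}, with the players exchanged if necessary, $f(\Adj(e_i,e_j))\le1/4$.

So assume that all entries of $R+C$ are at most $5/3$, and suppose for a contradiction that $f(\Adj(x,y))>1/4$. Exchanging the players and replacing $\lambda$ by $-\lambda$ preserves Definition~\ref{def:sp}, so we may assume $f_R\ge f_C$. Lemma~\ref{lem:adj} applies with $w=a_0$ and $z=b_0$. In particular, $0\le H,H'<3/4$.

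\medskip\noindent\emph{Step 1. A lower bound on the weighted regret.}
Let $c=\sigma-\max\{1/4,H\}$. By \eqref{eq:adj},
\[
\rho f_R+\sigma f_C=f_R-\sigma(f_R-f_C)>\tfrac14-c\,(f_R-f_C).
\]
If $c\le0$, the right side is at least $1/4$. If $c>0$, then $c\le\sigma-1/4$ and Lemma~\ref{lem:diff} give $c\,(f_R-f_C-\frac7{24}H)\le\delta$; moreover $c\le\sigma-H$. In both cases,
\[
\rho f_R+\sigma f_C>\frac14-\frac7{24}H(\sigma-H)^+-\delta .
\]
Comparing this with Proposition~\ref{prop:upper} yields
\begin{equation}\label{eq:contra}
\frac7{288}<E+\frac1{2k}+2\delta,\qquad\text{where}\quad
E:=q(\lambda)H+q(-\lambda)H'-\frac{59}{48}\lambda^2+\frac7{24}H(\sigma-H)^+ .
\end{equation}

\medskip\noindent\emph{Step 2. The bound $E<0.0241$.}
First suppose that $\lambda\ge0$ or $H\ge\sigma$. Then $H(\sigma-H)^+\le1/16$. Using $H,H'\le3/4$, we get
\[
E\le\frac34\Bigl(\frac{17}{12}\lambda^2+\frac{|\lambda|}{24}\Bigr)-\frac{59}{48}\lambda^2+\frac7{384}
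=\frac{|\lambda|}{32}-\frac{\lambda^2}6+\frac7{384}\le\frac3{2048}+\frac7{384}<0.02 .
\]
Otherwise $\mu:=-\lambda\in(0,1/4]$ and $H<\sigma=\frac12+\mu$. Here $q(\lambda)=(17\mu^2+\mu)/24$ and $q(-\lambda)H'\le17\mu^2/32$, so
\[
E\le\frac H{24}\Bigl(\frac72+8\mu+17\mu^2-7H\Bigr)-\frac{67}{96}\mu^2
\le\frac{(7+16\mu+34\mu^2)^2-1876\mu^2}{2688}.
\]
The last step uses $H(u-7H)\le u^2/28$, valid for all real $u$. Since $\mu\le1/4$, the numerator is
\[
49+224\mu-1144\mu^2+1088\mu^3+1156\mu^4\le49+224\mu-799\mu^2\le49+\frac{224^2}{4\cdot799}<64.7 .
\]
Hence $E<64.7/2688<0.0241$.

\medskip\noindent\emph{Step 3. The contradiction.}
With $k=20000$ and $\delta=1/k$, we have $\frac1{2k}+2\delta=0.000125$. The right side of \eqref{eq:contra} is therefore below $0.024225$, whereas $7/288>0.0243$.
\end{proof}

\begin{remark}\label{rem:lower}
We do not claim that $1/4$ is tight for Algorithm~\ref{algo:main}, but its ratio is at least $5/24\approx0.2083$. Consider
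\[
R=\begin{pmatrix}0&0\\5/24&5/6\end{pmatrix},\qquad C=R^T .
\]
No entry of $R+C$ exceeds $5/3$, and the descent starts at $(e_1,e_1)$. There, the choice $\lambda=0$, $a_j=b_j=e_2$ gives
\[
T(x',y')=\Phi(e_1,e_1)+\frac56\Bigl(\frac14-\sum_j\alpha_j(0)s_j\Bigr)(x_2'+y_2').
\]
The coefficient is positive by \eqref{eq:abel}, since $\int_0^1\varphi_0=1/4$ and $\varphi_0$ is strictly decreasing. As $T$ is a lower bound for the function minimized in Algorithm~\ref{algo:dp}, the descent returns $(e_1,e_1)$. Finally, $f_C(x',e_1)\ge5/24$ and $f_R(e_1,y')\ge5/24$ for all $x'$ and $y'$, so the adjustment does not help.
\end{remark}

\section{Symmetric Games}\label{sec:sym}

A game is \emph{symmetric} if $m=n$ and $C=R^T$. In such a game one usually asks for a \emph{symmetric} pair $(x,x)$. The two regrets are then equal, so the loss from the third step above disappears.

\begin{theorem}\label{thm:sym}
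Given a symmetric bimatrix game and an integer $k\ge1$, one can compute a symmetric $(12/55+2/k)$-approximate Nash equilibrium in time polynomial in $k$ and the size of the game.
\end{theorem}

We first show that the descent can respect the symmetry.

\begin{lemma}\label{lem:symsp}
In a symmetric game, Proposition~\ref{prop:descent} holds with the additional requirements $x=y$, $\lambda=0$, and $a_j=b_j$ for all $j$.
\end{lemma}

\begin{proof}
We have $h_R=h_C$ and $N_\lambda(x,y)=N_{-\lambda}(y,x)$. Algorithm~\ref{algo:dp} starts at a symmetric pair. Whenever its current pair is symmetric, the convex function $\widetilde\Phi$ and the convex set $K$ of that iteration are invariant under $(x,y)\mapsto(y,x)$. The midpoint of a minimizer and its mirror image is thus a symmetric minimizer. We use this minimizer and round both of its strategies in the same way. The output is then a symmetric $\delta$-stationary point $(x,x)$.

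Let $(\lambda,(a_j),(b_j))$ be its dual solution, with function $T$, and set
\[
\bar a_j=\frac{\alpha_j(\lambda)a_j+\alpha_j(-\lambda)b_j}{2\alpha_j(0)} .
\]
This is a convex combination of two maximizers in $h_R(s_j,x)$, so it is a maximizer as well. The function in Definition~\ref{def:sp} that belongs to $(0,(\bar a_j),(\bar a_j))$ is $\frac12\bigl(T(x',y')+T(y',x')\bigr)$, which is at least $\Phi(x,x)-\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Apply Lemma~\ref{lem:symsp} with $\delta=1/k$, and write $\alpha_j=\alpha_j(0)$. Let $W=\sum_{j=0}^k\alpha_ja_j$. For $1\le l\le k$, let
\[
W_l=\sum_{j<l}\alpha_ja_j,\qquad m_l=\sum_{j<l}\alpha_j>0,\qquad p_l=W_l/m_l .
\]
The algorithm returns the best of the pairs $(x,x),(p_1,p_1),\dots,(p_k,p_k)$. Let $\epsilon$ be its regret.

Since $\epsilon\le f(p_l,p_l)\le1-R(p_l,p_l)$, and since $W-W_l$ is nonnegative with total mass $\frac12-m_l$, we have
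\[
R(W,W_l)\le m_l^2(1-\epsilon)+\Bigl(\frac12-m_l\Bigr)m_l=\frac{m_l}2-\epsilon m_l^2 .
\]
Exactly $k(1-s_j)$ indices $l\in\{1,\dots,k\}$ satisfy $l>j$. Hence the quantity $P$ of Proposition~\ref{prop:key} satisfies
\[
P=2\sum_{i,j}\alpha_i\alpha_j(1-s_j)R(a_i,a_j)=\frac2k\sum_lR(W,W_l)\le\frac1k\sum_lm_l-\frac{2\epsilon}k\sum_lm_l^2 .
\]
By the same count, $\frac1k\sum_lm_l$ and $\frac1k\sum_lm_l^2$ are the sums in Lemma~\ref{lem:weights}(b) and (c) for $\lambda=0$. As $q(0)=0$, Proposition~\ref{prop:key} gives
\[
\epsilon\le f(x,x)\le P+\delta\le\frac14+\frac1{2k}-\frac7{48}\epsilon+\frac1k .
\]
Therefore $\epsilon\le\frac{12}{55}+\frac{72}{55k}\le\frac{12}{55}+\frac2k$.
\end{proof}

\section{Discussion}\label{sec:disc}

We close with three problems.

\begin{enumerate}
\item Determine the tight ratio of Algorithm~\ref{algo:main}.
\end{enumerate}
By Theorem~\ref{thm:main} and Remark~\ref{rem:lower}, it lies between $5/24$ and $1/4$. A description of the worst cases, like the one in \cite{CDHLL} for the TS algorithm, would show where the next improvement should be sought.

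\begin{enumerate}[resume]
\item Find the best objective function of this kind.
\end{enumerate}
We chose the weights so that every estimate can be checked by hand, and we have no reason to think they are optimal. One could allow penalties larger than $1$, test stationarity in other directions, or combine the new descent with the stronger adjustments of \cite{DFM,LL}.

\begin{enumerate}[resume]
\item Find a fast version of the descent.
\end{enumerate}
Our constants $k$ and $1/\delta$ are large, and we have not tested the algorithm experimentally. It would be useful to reach the same ratio with matrix-vector products alone, without solving linear programs.

\appendix

\section{Calculations for the Weights}\label{app:calc}

We prove Lemma~\ref{lem:weights}. Write $\varphi=\varphi_\lambda$, $\alpha_j=\alpha_j(\lambda)$, and $v=1/(1+s)$. Then $v\in[1/2,1]$ and $\varphi(s)=v^2/2+\lambda v^4$. We use
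\[
\int_0^s\varphi=\frac{1-v}2+\lambda\,\frac{1-v^3}3,\qquad
\int_0^1v^2\,ds=\frac12,\qquad\int_0^1v^4\,ds=\frac7{24},\qquad\int_0^1v^8\,ds=\frac{127}{896}.
\]
By \eqref{eq:tails} and summation by parts, for $1\le i\le k$,
\begin{equation}\label{eq:abel}
\begin{gathered}
\sum_{j<i}\alpha_j=\rho-\varphi(s_i),\qquad
\sum_{j<i}\alpha_js_j=\frac1k\sum_{l=1}^i\varphi(s_l)-s_i\varphi(s_i),\\
\sum_{j=0}^k\alpha_js_j=\frac1k\sum_{l=1}^k\varphi(s_l).
\end{gathered}
\end{equation}

\medskip\noindent\textbf{Part (a).}
By \eqref{eq:abel}, the left side equals
\[
(\sigma+\rho s_i)\varphi(s_i)+\frac\sigma k\sum_{l=1}^i\varphi(s_l)-\rho\sigma .
\]
Since $\varphi$ is decreasing, this is at most $J(s_i)$, where $J(s):=(\sigma+\rho s)\varphi(s)+\sigma\int_0^s\varphi-\rho\sigma$. We have $\sigma+\rho s=\frac1{2v}+\lambda\frac{1-2v}v$, so
\begin{align*}
(\sigma+\rho s)\varphi(s)&=\frac v4+\lambda\Bigl(\frac v2-v^2+\frac{v^3}2\Bigr)+\lambda^2(v^3-2v^4),\\
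\sigma\int_0^s\varphi&=\frac{1-v}4+\lambda\Bigl(\frac{1-v^3}6-\frac{1-v}2\Bigr)-\lambda^2\,\frac{1-v^3}3 .
\end{align*}
Adding these and subtracting $\rho\sigma=\frac14-\lambda^2$ gives
\[
J(s)=-\lambda\,\frac{(1-v)^3}3+\lambda^2\Bigl(\frac23+\frac43v^3-2v^4\Bigr).
\]
On $[1/2,1]$ we have $0\le(1-v)^3/3\le1/24$. The coefficient of $\lambda^2$ has derivative $4v^2(1-2v)\le0$, so it is at most its value $17/24$ at $v=1/2$. Thus $J(s)\le q(\lambda)$.

\medskip\noindent\textbf{Part (b).}
Since $\varphi$ is positive and decreasing, \eqref{eq:abel} gives
\[
\sum_j\alpha_js_j\ge\int_0^1\varphi-\frac{\varphi(0)}k=\frac14+\frac7{24}\lambda-\frac\rho k .
\]
Subtract this from $\sum_j\alpha_j=\frac12+\lambda$.

\medskip\noindent\textbf{Part (c).}
The number of $l\in\{1,\dots,k\}$ with $l>i$ and $l>j$ is $k\min\{1-s_i,1-s_j\}$. By \eqref{eq:abel}, the sum therefore equals $\frac1k\sum_{l=1}^kG(s_l)$, where
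\[
G(s):=\bigl(\rho-\varphi_\lambda(s)\bigr)\bigl(\sigma-\varphi_{-\lambda}(s)\bigr)=\frac{(1-v^2)^2}4-\lambda^2(1-v^4)^2 .
\]
Both factors of $G$ are nonnegative and increasing. So the sum is at least
\[
\int_0^1G=\frac7{96}-\Bigl(\frac5{12}+\frac{127}{896}\Bigr)\lambda^2\ge\frac7{96}-\frac9{16}\lambda^2 .
\]

\medskip\noindent\textbf{Part (d).}
We have $\gamma_j=(1+s_j)^{-4}-(1+s_{j+1})^{-4}$ for $j<k$, and $\gamma_k=1/16$. These numbers are positive and sum to $1$. Taking the coefficient of $\lambda$ in the last identity of \eqref{eq:abel} gives
\[
\sum_j\gamma_js_j=\frac1k\sum_{l=1}^k(1+s_l)^{-4}\le\int_0^1v^4\,ds=\frac7{24}.
\]

\section{Descent Procedure}\label{app:DP}

We prove Proposition~\ref{prop:descent} by a standard trust-region argument. Let $X=\Delta_m\times\Delta_n$ and $\eta=\delta/10$. Given a current pair $(\bar x,\bar y)\in X$, we linearize the only nonconvex term of $\Phi_\lambda$ and define
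\begin{align*}
\ell_\lambda(x,y)&:=N_\lambda(x,\bar y)+N_\lambda(\bar x,y)-N_\lambda(\bar x,\bar y),\\
\widetilde\Phi(x,y)&:=\max_{\lambda=\pm1/4}\Bigl\{\sum_j\alpha_j(\lambda)h_R(s_j,y)+\sum_j\alpha_j(-\lambda)h_C(s_j,x)-\ell_\lambda(x,y)\Bigr\},\\
K&:=(1-\eta)(\bar x,\bar y)+\eta X .
\end{align*}
The entries of $N_\lambda$ lie in $[0,1]$, and $N_\lambda(x,y)-\ell_\lambda(x,y)=N_\lambda(x-\bar x,y-\bar y)$. Hence
\begin{equation}\label{eq:model}
|\Phi-\widetilde\Phi|\le2\eta^2\quad\text{on }K .
\end{equation}
Minimizing $\widetilde\Phi$ over $K$ is the following linear program in $(x,y)\in K$ and free variables $t,u_j,u_j'$:
\begin{equation}\label{eq:lp}
\begin{aligned}
\text{minimize}\quad&t\\
\text{s.t.}\quad&t\ge\sum_j\alpha_j(\lambda)u_j+\sum_j\alpha_j(-\lambda)u_j'-\ell_\lambda(x,y)&&(\lambda=\pm1/4),\\
&u_j\ge(R-s_jC)(e_i,y)&&(0\le j\le k,\ 1\le i\le m),\\
&u_j'\ge(C-s_jR)(x,e_i)&&(0\le j\le k,\ 1\le i\le n).
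\end{aligned}
\end{equation}

\begin{algorithm}[ht]
\caption{Finding a $\delta$-stationary point of $\Phi$}\label{algo:dp}
\begin{algorithmic}[1]
\REQUIRE Payoff matrices $R,C$, an integer $k$, and a precision $\delta$.
\STATE $\eta\leftarrow\delta/10$, $D\leftarrow\lceil2(m+n)/\eta^2\rceil$, $(\bar x,\bar y)\leftarrow(e_1,e_1)$.
\LOOP
\STATE Solve \eqref{eq:lp}. Let $(x,y)$ be a minimizer and $t$ the optimal value.
\IF{$t>\Phi(\bar x,\bar y)-5\eta^2$}
\RETURN $(x,y)$
\ENDIF
\STATE Round each coordinate of $(x,y)$ up or down to a multiple of $1/D$ so that the result lies in $X$, and let $(\bar x,\bar y)$ be the result.
\ENDLOOP
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Proposition~\ref{prop:descent}]
\emph{Running time.} The function $\Phi$ takes values in $[-2,1]$ and is $2$-Lipschitz in the $\ell_1$ norm on $X$. Rounding therefore changes it by at most $2(m+n)/D\le\eta^2$. By \eqref{eq:model}, every iteration that does not return lowers $\Phi(\bar x,\bar y)$ by at least $5\eta^2-2\eta^2-\eta^2=2\eta^2$. So there are $O(\delta^{-2})$ iterations. Because of the rounding, every linear program has polynomial encoding length.

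\emph{The dual solution.} Consider the last iteration, and take optimal dual multipliers for the three groups of constraints in \eqref{eq:lp}. Since $t$ is free, the two multipliers $\theta_+,\theta_-\ge0$ of the first group sum to $1$. Put $\lambda=(\theta_+-\theta_-)/4$. Since $u_j$ is free, the multipliers of its $m$ constraints sum to
\[
\theta_+\alpha_j(1/4)+\theta_-\alpha_j(-1/4)=\alpha_j(\lambda)>0 .
\]
They can thus be written as $\alpha_j(\lambda)a_j$ with $a_j\in\Delta_m$. Likewise, the multipliers for $u_j'$ are $\alpha_j(-\lambda)b_j$ with $b_j\in\Delta_n$. By complementary slackness, $a_j$ attains $h_R(s_j,y)$ and $b_j$ attains $h_C(s_j,x)$. By strong duality, the affine function
\[
\widetilde T(x',y'):=\sum_j\alpha_j(\lambda)(R-s_jC)(a_j,y')+\sum_j\alpha_j(-\lambda)(C-s_jR)(x',b_j)-\ell_\lambda(x',y')
\]
is at least $t$ on $K$.

\emph{Stationarity.} We have $\widetilde T(\bar x,\bar y)\le\Phi_\lambda(\bar x,\bar y)\le\Phi(\bar x,\bar y)<t+5\eta^2$. For any $(x',y')\in X$, the point $(1-\eta)(\bar x,\bar y)+\eta(x',y')$ lies in $K$. Therefore
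\[
t\le(1-\eta)(t+5\eta^2)+\eta\,\widetilde T(x',y'),
\]
which implies $\widetilde T(x',y')\ge t-5\eta$. Next, since $(x,y)\in K$,
\[
|T(x',y')-\widetilde T(x',y')|\le|N_\lambda(x',y-\bar y)|+|N_\lambda(x-\bar x,y')|+|N_\lambda(x,y)-N_\lambda(\bar x,\bar y)|\le4\eta .
\]
Finally, $t=\widetilde\Phi(x,y)\ge\Phi(x,y)-2\eta^2$ by \eqref{eq:model}. Altogether,
\[
T(x',y')\ge\Phi(x,y)-9\eta-2\eta^2\ge\Phi(x,y)-\delta .\qedhere
\]
\end{proof}

\end{document}
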